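\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title[The number of superabundant numbers]
{An asymptotic formula for the number of superabundant numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
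An integer $n$ is superabundant if $\sigma(n)/n$ exceeds all earlier values of this quotient. Under a zero-density estimate which is much weaker than the Riemann hypothesis, we prove that the number of superabundant numbers up to $X$ is asymptotic to $c(\log X)^{73/60}(\log\log X)^{-8/5}$, and we find the limit law for the ratio of consecutive superabundant numbers. The constant and the law are expressed through random lattices in $\R^4$. The order of magnitude is proved without any hypothesis. All the results hold for the sum of the $\kappa$-th powers of divisors, for every $\kappa>0$.
\end{abstract}
\maketitle

\section{Introduction}\label{Sec:Intro}
Let $\kappa>0$ and $\sigma_\kappa(n)=\sum_{d\mid n}d^\kappa$. We call $n$ a \emph{$\kappa$-highly composite number} ($\kappa$-HCN) if
\[
 \frac{\sigma_\kappa(m)}{m^\kappa}<\frac{\sigma_\kappa(n)}{n^\kappa}\qquad\text{for all }m<n,
\]
and we let $Q_\kappa(X)$ count the $\kappa$-HCNs up to $X$. These are the generalised highly composite numbers of Ramanujan \cite[\S59]{Ra}. For $\kappa=1$ they are the \emph{superabundant numbers} of Alaoglu and Erd\H os \cite{AE}.

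The $\kappa$-HCNs govern the large values of $\sigma_\kappa(n)$. For example, the least counterexample to Robin's inequality would be superabundant \cite{AF}. Among them are the $\kappa$-superior highly composite numbers ($\kappa$-SHCNs), which maximize $\sigma_\kappa(n)/n^{\kappa+\varepsilon}$ for some $\varepsilon>0$ and can be written down explicitly. Ramanujan used the $\kappa$-SHCNs to study the maximal order of $\sigma_\kappa(n)$ under the Riemann hypothesis. Akatsuka \cite{Ak} showed that, for $1/2\le\kappa<1$, Ramanujan's formula is equivalent to the absence of zeros of $\zeta(s)$ in $\mathrm{Re}(s)>\kappa$.

The full sequence of $\kappa$-HCNs has no such description, and its distribution is an old problem. Alaoglu and Erd\H os \cite{AE} proved
\[
 Q_1(X)\gg\frac{\log X\log\log X}{(\log\log\log X)^2}.
\]
Erd\H os and Nicolas \cite{EN} improved this to $Q_1(X)\ge(\log X)^{1+c}$ for every $c<5/48$ and large $X$. We have found no better lower bound in the literature, and no upper bound by a fixed power of $\log X$. For the records of the number of divisors, Erd\H os \cite{Er} and Nicolas \cite{Ni} bounded the counting function between two different powers of $\log X$, and Nicolas conjectured that the true exponent is $\log30/\log16$.

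In this paper we determine the distribution of the $\kappa$-HCNs for all $\kappa>0$. The answer involves the space $\cL$ of unimodular lattices in $\R^4$ and its $\SL_4(\R)$-invariant probability measure $\mu$. For $y\in\R^3$ and $u\ge0$ we put
\begin{gather*}
 \cP(y,u)=\{(t,w)\in\R\times\R^3:|y+w|^2-|y|^2\le t\le u\},\\
 \Psi(u)=\int_{\R^3}\mu\{\Gamma\in\cL:\Gamma\cap\cP(y,u)=\{0\}\}\,dy.
\end{gather*}
The set $\cP(y,u)$ has volume $V=\frac{8\pi}{15}(u+|y|^2)^{5/2}$. The integrand is at least $1-V$ by Siegel's mean value theorem, and it is $O(1/V)$ by \cite[Theorem 2.2]{AM}. Hence $0<\Psi(0)<\infty$, and $\Psi(u)$ decreases to $0$ as $u\to\infty$. We also put
\[
 A_\kappa=\bigl(192\cdot24^{1/(3\kappa)}\kappa^{-3}\bigr)^{1/5}.
\]
Let $n^+$ be the least $\kappa$-HCN exceeding $n$, and let $Q_\kappa(X;u)$ count the $\kappa$-HCNs $n\in[3,X]$ with
\begin{equation}\label{eq:gap}
 \log\frac{n^+}{n}>u\,\frac{(\log\log n)^{8/5}}{A_\kappa(\log n)^{13/60}}.
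\end{equation}
Thus $Q_\kappa(X;0)=Q_\kappa(X)+O(1)$. Finally, let $N(\sigma,T)$ count the zeros of $\zeta(s)$ with $\mathrm{Re}(s)\ge\sigma$ and $|\mathrm{Im}(s)|\le T$, and consider the estimate
\begin{equation}\label{eq:ZD}
 N(\sigma,T)\le T^{A(1-\sigma)+o(1)}\qquad\text{for each }\sigma\in[\tfrac12,1).
\end{equation}
Our main result is the following.

\begin{Theorem}\label{Thm1}
Assume the Riemann hypothesis, or merely that \eqref{eq:ZD} holds with some $A<15/7$. Then for every $\kappa>0$ and $u\ge0$ we have, as $X\to\infty$,
\[
 Q_\kappa(X;u)=\Bigl(\frac{60}{73}A_\kappa\Psi(u)+o(1)\Bigr)\frac{(\log X)^{73/60}}{(\log\log X)^{8/5}}.
\]
\end{Theorem}

In particular, the normalized gaps have the limit law $1-\Psi(u)/\Psi(0)$, which does not depend on $\kappa$. Alaoglu and Erd\H os also conjectured that for each superabundant $n$ there are primes $p,q$ such that $np$ and $n/q$ are superabundant. This is false in general (see \cite{BS}), but our proof shows that the exceptions are rare.

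\begin{Cor}\label{Cor2}
Under the assumption of Theorem {\rm\ref{Thm1}}, the number of superabundant numbers up to $X$ is asymptotic to
\[
 \frac{60}{73}\,2^{7/5}\,3^{4/15}\,\Psi(0)\,\frac{(\log X)^{73/60}}{(\log\log X)^{8/5}}.
\]
For all but a proportion $o(1)$ of these numbers $n$, both $n/q$ and $np$ are superabundant, where $q$ is the largest prime factor of $n$ and $p$ is the next prime.
\end{Cor}

We outline the proof. A $\kappa$-HCN arises from a $\kappa$-SHCN by moving, for each $k$, the place where the prime exponents drop below $k$. Typically only the places with $k\le4$ move. Then $\log n$ is nearly linear in four integer variables, and the loss against the $\kappa$-SHCN is nearly quadratic. The condition that $n$ is a $\kappa$-HCN becomes the condition that a certain lattice has no nonzero point in $\cP(y,0)$. We show that these lattices are equidistributed in $\cL$ (Proposition \ref{Prop:equi}). Most of the work goes into showing that degenerate lattices and irregularly spaced primes do not produce a comparable number of further $\kappa$-HCNs (Proposition \ref{Prop:tail}). Both propositions are unconditional, and they also give

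\begin{Theorem}\label{Thm3}
For every $\kappa>0$ and large $X$ we have, unconditionally,
\[
 Q_\kappa(X)\asymp_\kappa\frac{(\log X)^{73/60}}{(\log\log X)^{8/5}}.
\]
\end{Theorem}

\begin{Remark}
The assumption in Theorem \ref{Thm1} is used once, to obtain the prime number theorem in almost all intervals of length about $y^{1/15}$ near $y$. It follows from the density hypothesis ($A=2$), whereas the value $A=30/13$ of Guth and Maynard \cite{GM} is not sufficient. According to \cite[\S6.2]{Gu}, a proof of the Riemann hypothesis was announced by L.~Alp\"oge in November 2026. We have not examined it and do not use it. Granting it, Theorem \ref{Thm1} and Corollary \ref{Cor2} hold with no assumption.

Our method does not settle the conjecture of Nicolas, which corresponds to $\kappa=0$. In that case the quantities $\theta_k$ below are constants, and we cannot average over them.
\end{Remark}

\begin{Remark}
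The comparison with a superior number through a ``benefit'' is the method of \cite{Er,Ni,EN}. The use of midpoints of integer vectors of equal parity is classical in the geometry of numbers (see \cite{Do}). Our equidistribution argument follows the scheme of Shah \cite{Sh2}; see Shah and Yang \cite{SY} for shrinking curves. Rational points near curves are counted by exponential sums in \cite{VV}, among other places. Gap laws were derived from Ratner's theorems by Elkies and McMullen \cite{EM}, and random lattices avoiding paraboloids occur in the work of Marklof and Str\"ombergsson \cite{MS}.
\end{Remark}

In \S\ref{Sec:primes} we collect facts on primes, and in \S\ref{Sec:HCN} we develop the benefit. In \S\ref{Sec:curve} and \S\ref{Sec:equi} we study a curve attached to the $\kappa$-SHCNs and the lattices along it. In \S\ref{Sec:large1} and \S\ref{Sec:large2} we bound the number of $\kappa$-HCNs with large benefit. The theorems are proved in \S\ref{Sec:pf1} and \S\ref{Sec:pf3}.

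\subsection*{Notation and Conventions}
\begin{itemize}
\item We fix $\kappa>0$. All constants may depend on it.
\item We write $p_j$ for the $j$-th prime, $P(n)$ for the largest prime factor of $n$, $\|t\|$ for the distance from $t$ to $\Z$, and $t_+=\max\{t,0\}$.
\item The parameter $Z$ tends to infinity, and $\xi=Z^{1/120}$. The real variable $x$ lies in $[Z,2Z]$, and $L=\log x$, $h=x^{3/5}$. Estimates are uniform in $x$.
\item The symbols $\PP$ and $\EE$ denote probability and expectation when $x$ is uniformly distributed in $[Z,2Z]$.
\end{itemize}

\section{Primes in short intervals}\label{Sec:primes}
We use three standard facts.
\begin{itemize}
\item[(P1)] We have $\pi(y+H)-\pi(y)\le2H/\log H$ for $H\ge2$ (Brun--Titchmarsh).
\item[(P2)] The estimate \eqref{eq:ZD} holds with $A=12/5$, and $\pi(y+H)-\pi(y)\sim H/\log y$ for $H\asymp y^{3/5}$ (Huxley \cite{Hu}).
\item[(P3)] If \eqref{eq:ZD} holds and $1-2/A<\theta<1/2$, then $\pi(y+H)-\pi(y)\sim H/\log y$ uniformly for $y^\theta\le|H|\le y^{1/2}$, as $y\to\infty$ outside a set of density zero.
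\end{itemize}
For $H=y^\theta$, (P3) is \cite[Theorem 1.1]{GT}. To get the uniform version, we use this case with a slightly smaller $\theta$ and average over the longer interval. The exceptional part of the average is controlled by (P1) and the Hardy--Littlewood maximal inequality.

We also need a power saving for the exceptional set.

\begin{Lemma}\label{Lem:exc}
Fix $\theta\in[\frac{17}{60},1)$. The set of $y\in[Y,2Y]$ with $\pi(y+y^\theta)-\pi(y)<y^\theta/(2\log y)$ has measure at most $Y^{1-3\theta/5+41/300+o(1)}$.
\end{Lemma}
\begin{proof}
Put $w=1-\theta$, and suppose that $N(\sigma,T)\le T^{A(\sigma)(1-\sigma)+o(1)}$ for $0\le\sigma<1$. By \cite[Theorem 1.2]{GT}, the exponent of the exceptional set is at most
\[
 \inf_{\eta>0}\ \sup\{w(1-\sigma)A(\sigma)+2\sigma-1:A(\sigma)\ge1/w-\eta\}.
\]
By the estimates of Ingham, Huxley, Ivi\'c and Heath-Brown, which are implied by \cite[Table 1]{GT}, we may take
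\[
 A(\sigma)=\frac1{1-\sigma},\quad\frac3{2-\sigma},\quad\frac3{3\sigma-1},\quad\frac3{2\sigma},\quad\frac4{4\sigma-1}
\]
on the five successive intervals with endpoints $0,\frac12,\frac34,\frac45,\frac{25}{28},1$. We have to show that
\[
 w\bigl((1-\sigma)A(\sigma)-\tfrac35\bigr)+2\sigma-1\le\tfrac{161}{300}\qquad\text{whenever }wA(\sigma)\ge1.
\]
On $[0,\frac34]$ the left side increases to $\frac12$. For $\sigma\ge\frac34$ the bracket is nonpositive, so the left side is at most $\sigma-3/(5A(\sigma))$. On the last three intervals this equals $(2\sigma+1)/5$, $3\sigma/5$ and $2\sigma/5+3/20$. The first two are at most $15/28$. On the last interval $wA(\sigma)\ge1$ gives $\sigma\le w+\frac14\le\frac{29}{30}$, so the third is at most $161/300$.
\end{proof}

\section{$\kappa$-highly composite numbers and their benefit}\label{Sec:HCN}
We set
\[
 f(n)=\log\frac{\sigma_\kappa(n)}{n^\kappa}=\sum_{k\ge1}\sum_{p^k\mid n}g_k(p),\qquad
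 g_k(t)=\log\Bigl(1+\frac1{t^\kappa+t^{2\kappa}+\dots+t^{k\kappa}}\Bigr).
\]
The function $g_k(t)$ decreases strictly in $t$ and in $k$. We call $n$ \emph{monotone} if the exponents of $2,3,5,\dots$ in $n$ are nonincreasing. Every $\kappa$-HCN is monotone, since exchanging two exponents that are out of order decreases $n$ and increases $f(n)$. A monotone $n$ is determined by the nonincreasing sequence $\nu_k=\#\{p:p^k\mid n\}$. The quantity $\log n$ is a sum of convex functions of the $\nu_k$, and $f(n)$ is a sum of concave functions of them.

Given $x$, we put $\varepsilon=g_1(x)/\log x$ and define $x_k>1$ and $\theta_k$ by
\[
 g_k(x_k)=\varepsilon\log x_k,\qquad\theta_k=\frac{\log x_k}{\log x}.
\]
Then $x=x_1>x_2>\cdots$, and $x_k\sim k^{1/(k\kappa)}x^{1/k}$ for fixed $k$. Since $g_k(t)\le t^{-k\kappa}$, we have $x_k\le\max\{2,x^{2/k}\}$ for all $k$. The function $e_k(t)=\log t-g_k(t)/\varepsilon$ vanishes at $x_k$, and
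\begin{equation}\label{eq:e}
 e_k(t')-e_k(t)\ge\log\frac{t'}t\quad(t'\ge t>1),\qquad
 e_k'(t)\sim\frac{\kappa L}{x_k}\quad(t\sim x_k,\ k\text{ fixed}).
\end{equation}

For a monotone $n$ we put $m_k=\nu_k-\pi(x_k)$. The first $m_k$ primes above $x_k$ (if $m_k\ge0$), or the last $|m_k|$ primes up to $x_k$ (if $m_k<0$), are said to be \emph{displaced at level $k$}. Summing over these primes, we define
\[
 b_k(m_k)=\sum|e_k(p)|,\qquad\ell_k(m_k)=\sum|\log(p/x_k)|.
\]
The function $b_k$ is convex. By \eqref{eq:e} we have $0\le\ell_k\le b_k$ and
\begin{equation}\label{eq:ellb}
 |\ell_k(m')-\ell_k(m)|\le|b_k(m')-b_k(m)|\qquad\text{if }mm'\ge0.
\end{equation}
Let $N$ be the $\kappa$-SHCN for which all $m_k$ vanish. Then
\begin{equation}\label{eq:id}
 \log\frac nN=\sum_{k\ge1}\bigl(L\theta_km_k+\ell_k(m_k)\bigr),\qquad
 \frac{f(n)-f(N)}{\varepsilon}=\log\frac nN-\sum_{k\ge1}b_k(m_k).
\end{equation}
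We call $B(n)=\sum_{k\ge2}b_k(m_k)$ the \emph{benefit} of $n$; note that level $1$ is omitted. Let $D(n)$ be the sum of $\log p$ over all primes displaced at levels $k\ge2$, with multiplicity. When a second monotone number $n'$ occurs, we write $m_k'$ for its coordinates and $v_k=m_k'-m_k$. If $v_k$ is even, we put
\[
 \partial_k=\tfrac12\bigl(b_k(m_k)+b_k(m_k')\bigr)-b_k\bigl(\tfrac12(m_k+m_k')\bigr)\ge0.
\]

The natural scales of the problem are
\[
 M=\Bigl(\frac{192\,x_2x_3x_4}{\kappa^3L^3}\Bigr)^{1/5}\sim A_\kappa\frac{x^{13/60}}{L^{3/5}},\qquad
 \Delta=\frac LM,\qquad M_k=\Bigl(\frac{2kx_k\Delta}{\kappa L^2}\Bigr)^{1/2}\quad(k=2,3,4).
\]
They satisfy $M_2M_3M_4=M$. Up to factors $Z^{o(1)}$, the quantities $M,\Delta,M_2,M_3,M_4$ equal $\xi^{26},\xi^{-26},\xi^{17},\xi^7,\xi^2$.

\begin{Lemma}\label{Lem:basic}
The following hold for monotone numbers.
\begin{enumerate}
\item We have $D(n)\ll B(n)+L^2(1+\sqrt{x_2B(n)})$.
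\item Fix $k\ge2$, and suppose $b_k(m)\le\beta\ll L$. Then $|m|\ll1+\sqrt{\beta x_k}$, the displaced primes are $\sim x_k$, and $\ell_k(m)\ll b_k(m)/L$. If $k\le4$ and $\beta=T\Delta$ with $T\ge\xi^{-1}$, then $|m|\ll M_k\sqrt T$.
\item The numbers $n$ with $B(n)\ll L$ give rise to only $Z^{o(1)}$ sequences $(\nu_k\bmod2)_{k\ge1}$.
\item Fix $k\ge2$. If $B(n),B(n')\ll L$, $j\ge k$ and $v_j$ is even, then $\partial_j\gg v_j^2/x_k$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The displaced primes with $e_k(p)\ge\frac12\log p$ contribute at most $2B(n)$. The others have $g_k(p)>\frac12\varepsilon\log p$. Hence $k\ll L$, $p\ll x_2$ and $|e_k(p)|\gg|p-x_k|/x_2$. There are therefore $O(1+\sqrt{x_2B(n)})$ of them at each level.

(2) By \eqref{eq:e} we have, for every $k$,
\begin{equation}\label{eq:blow}
 b_k(m)\ge\sum_{0\le j<|m|}\log(1+j/x_k).
\end{equation}
This gives the first bound. The next two claims follow from the prime number theorem and \eqref{eq:e}. For the last claim we may assume $|m|\ge\xi$. By (P1), half of the displaced primes are then at distance $\gg|m|L$ from $x_k$. So $b_k(m)\gg m^2L^2/x_k\asymp\Delta m^2/M_k^2$.

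(3) There is a constant $C$ such that $e_k(2)\ge\frac12\log2$ for $k\ge CL$. Hence only $O(L)$ of the $\nu_k$ are nonzero. Fix $\eta>0$. For $\eta L/2\le k\le\eta L$ we have $x_k\ll_\eta1$, and summing \eqref{eq:blow} over these $k$ gives $\nu_{\lfloor\eta L\rfloor}\ll_\eta1$. Thus $\nu_k\ne\nu_{k+1}$ for at most $\eta L+O_\eta(1)$ values of $k$. Since $\eta$ is arbitrary, the parity changes at $o(L)$ places among the first $O(L)$. There are $e^{o(L)}$ such sequences.

(4) Let $|v_j|=2r$, and let $\nu$ be the smaller of the two values of $\nu_j$. Then
\[
 2\partial_j=\sum_{i=1}^r\bigl(e_j(p_{\nu+r+i})-e_j(p_{\nu+i})\bigr).
\]
All these primes are $O(x_k)$ by (2) and monotonicity, so each term is $\gg r/x_k$.
\end{proof}

Let $\cM(x)$ be the set of monotone $n$ with $x<P(n)\le x+h$, and let $\cR(x)$ be the set of $\kappa$-HCNs in $\cM(x)$. By (P2), $\nu_1$ takes $(1+o(1))h/L$ values on $\cM(x)$. We put
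\[
 V_k(\beta)=\#\{m:b_k(m)\le\beta\}\ge1.
\]
Let $\cB$ be the set of $x$ such that $|e_k(p)|\le\xi^{-25}$ for some prime $p$ and some $k\ge5$.

\begin{Lemma}\label{Lem:triv}
We have $\PP(\cB)\le\xi^{-1+o(1)}$. Let $\beta\le\xi^{-25}$. If $x\notin\cB$, then $B(n)\le\beta$ implies $m_k=0$ for all $k\ge5$, and
\[
 \#\{n\in\cM(x):B(n)\le\beta\}\ll(h/L)V_2(\beta)V_3(\beta)V_4(\beta).
\]
If $x\in\cB$, the same bound holds with an extra factor $Z^{o(1)}$.
\end{Lemma}
\begin{proof}
The condition $|e_k(p)|\le\xi^{-25}$ with $k\ge5$ requires $k\ll L$ and $p\ll\xi^{24}$. For each such pair it confines $\log x$ to an interval of length $O(\xi^{-25})$. This bounds $\PP(\cB)$. The claims for $x\notin\cB$ are clear. For any $x$, Lemma \ref{Lem:basic} (4) shows that $(\nu_k)_{k\ge5}$ is determined by its parities when $B(n)\le\beta$. We then apply Lemma \ref{Lem:basic} (3).
\end{proof}

\begin{Lemma}\label{Lem:apriori}
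For $n\in\cR(x)$ we have $B(n)\ll L$. Moreover, $\log(n/N)$ and $(f(n)-f(N))/\varepsilon$ are $O(h)$, and $\log n\sim x$.
\end{Lemma}
\begin{proof}
We order all pairs $(p,k)$ by decreasing $g_k(p)/\log p$ and form the partial products of the primes $p$. Let $N^*\le n<N^*p$ be two consecutive products, and let $\varepsilon^*$ be the ratio $g_k(p)/\log p$ of the added pair. We write $\varepsilon^*=g_1(x^*)/\log x^*$ and mark the quantities attached to $x^*$ with a star.

The number $N^*$ maximizes $f(\cdot)-\varepsilon^*\log(\cdot)$, and $f(n)\ge f(N^*)$. Hence \eqref{eq:id} gives $\sum_{k\ge1}b_k^*\le\log p\le\log x^*$. If $|P(n)-x^*|>(x^*)^{3/5}$, then (P2) would give $b_1^*\gg(x^*)^{1/5}/\log x^*$. Therefore $x^*=x+O(h)$, and
\[
 e_k(p)=(\varepsilon^*/\varepsilon)e_k^*(p)+O(x^{-2/5}\log p).
\]
The primes displaced for both $x$ and $x^*$ contribute $O(B^*(n)+x^{-2/5}D^*(n))=O(L)$ to $B(n)$. A prime displaced only for $x$ has $e_k(p)e_k^*(p)\le0$, so that $k\ll L$ and $|e_k(p)|\ll Lx^{-2/5}$. There are $O(L^2x^{1/10})$ such pairs with $k\ge2$, and they contribute $o(1)$. Thus $B(n)\ll L$. The other claims follow from \eqref{eq:id}, Lemma \ref{Lem:basic} (1) and $\log N\sim x$.
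\end{proof}

Let $n\in\cM(x)$, and let $n'$ be monotone with $|v_1|\le x^{1/2}$. By (P2), the primes added or removed at level $1$ are $x+O(h)$. So \eqref{eq:id} gives
\begin{equation}\label{eq:comp}
\begin{aligned}
 \log\frac{n'}n&=Lv_1+\sum_{k\ge2}\bigl(L\theta_kv_k+\ell_k(m_k')-\ell_k(m_k)\bigr)+O(|v_1|Lx^{-2/5}),\\
 \frac{f(n')-f(n)}\varepsilon&=\log\frac{n'}n+B(n)-B(n')+O(|v_1|Lx^{-2/5}).
\end{aligned}
\end{equation}
The error terms will be negligible because
\begin{equation}\label{eq:negl}
 L^{O(1)}x^{-2/5}\sqrt{x_2\beta}=o(\beta)\qquad\text{for }\beta\ge x^{-1/4}.
\end{equation}

\begin{Lemma}\label{Lem:rival}
Let $n\in\cM(x)$ with $B(n)\ll\Delta$. Let $n'$ be monotone with $f(n')\ge f(n)$ and $\log(n'/n)\le O(\Delta)$. Then \eqref{eq:comp} holds with error terms $o(\Delta)$. In particular,
\[
 B(n')\le B(n)+\log(n'/n)+o(\Delta).
\]
\end{Lemma}
\begin{proof}
By convexity, $b_1(m_1)-b_1(m_1')\le|v_1|e_1(P(n))\ll|v_1|Lx^{-2/5}$. Put $\beta=\Delta+B(n')+|\log(n'/n)|$. Then \eqref{eq:id} and $f(n')\ge f(n)$ give $\beta\ll\Delta+|v_1|Lx^{-2/5}$. On the other hand,
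\[
 |v_1|\log2\le|\log(n'/n)|+D(n)+D(n')\ll\beta+L^2\sqrt{x_2\beta}.
\]
By \eqref{eq:negl} we have $|v_1|Lx^{-2/5}=o(\beta)$. Hence $\beta\ll\Delta$, and the lemma follows.
\end{proof}

\section{The curve attached to $\kappa$-SHCNs}\label{Sec:curve}
We study the curve $x\mapsto(\theta_2,\theta_3,\theta_4)$. We use $z=\theta_2$ as a parameter and write $\theta_k=\phi_k(z)$. Let $J$ be the range of $z$ for $x\in[Z/2,4Z]$.

\begin{Lemma}\label{Lem:curve}
We have $z-\frac12\asymp L^{-1}$ and $-dz/dL\asymp L^{-2}$. There are functions $\phi_3^0,\phi_4^0$, analytic near $\frac12$ and independent of $Z$, such that $1,z,\phi_3^0,\phi_4^0$ are linearly independent and
\[
 \phi_k^{(j)}=(\phi_k^0)^{(j)}+O_j(Z^{-\kappa/5})\qquad(j\ge0,\ k=3,4)
\]
on $J$. Moreover, $\phi_3''\asymp L^{-1}$ on $J$, and $\psi=\phi_4''/\phi_3''$ satisfies $\psi\asymp1$ and $|\psi'|\asymp1$ there.
\end{Lemma}
\begin{proof}
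We write $g_k(t)=t^{-k\kappa}\exp r_k(t^{-\kappa})$, where $r_k$ is holomorphic near $0$ and $r_k(0)=0$. Then $\theta=\theta_k$ solves
\[
 k\theta+\frac{\log\theta}{\kappa L}=1+\frac{r_k(e^{-\kappa\theta L})-r_1(e^{-\kappa L})}{\kappa L}.
\]
Let $\theta_k^0$ be the solution near $1/k$ when the right side is replaced by $1$. By Rouch\'e's theorem, $\theta_k-\theta_k^0\ll Z^{-\kappa/4+o(1)}$ for $k\le4$ and complex $L$ with $|L-\log Z|\le3$. By Cauchy's formula the same bound holds for each derivative with respect to $L$, when $x\in[Z/2,4Z]$.

Put $s=1/(1+\kappa L)$, $a_k=\log k$ and $\omega_k=k\theta_k^0-1$. Then $\omega_k=s(a_k+\omega_k-\log(1+\omega_k))$. Hence $\omega_k$ is analytic at $s=0$, and
\[
 \omega_k=a_ks+\tfrac12a_k^2s^3-\tfrac13a_k^3s^4+O(s^5).
\]
Eliminating $s$, we obtain
\[
 \omega_k=\frac{a_k}{a_2}\omega_2+\frac{a_k(a_k-a_2)}{2a_2^3}\Bigl(\omega_2^3-\frac{2(a_k+a_2)}{3a_2}\omega_2^4\Bigr)+O(\omega_2^5).
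\]
This defines $\phi_k^0$ through $\theta_k^0=\phi_k^0(\theta_2^0)$. Since $a_2<a_3<a_4$, all the claims hold for the functions $\theta_k^0$ and $\phi_k^0$. Converting derivatives in $L$ into derivatives in $z$ costs only powers of $L$, so the lemma follows.
\end{proof}

In particular, the density of $z$ under $\PP$ is $O(L^2)$, and $|J|\asymp L^{-2}$.

\begin{Lemma}\label{Lem:dual}
Fix $C\ge1$. Let $Z^{1/10}\le R\le Z$, $H_2\ge R^{1/3}$, $H_3\ge1$ and $1\le H_4\le R^{1/7}$. The probability that some integer $q\in[1,R]$ satisfies $\|q\theta_k\|\le C/H_k$ for $k=2,3,4$ is
\[
 \ll\frac R{H_2H_3H_4}+\frac{L^{O(1)}R^{2/3}}{H_2H_4^{1/3}}.
\]
\end{Lemma}
\begin{proof}
Decreasing $H_3$ if necessary, we may assume $H_3\le R^{1/3}H_4^{-2/3}$. Then $H_2\ge H_3,H_4$. The conditions give $z=a/q+O(1/(qH_2))$ for an integer $a$ with $a/q\in J$ and $\|q\phi_k(a/q)\|\ll1/H_k$ for $k=3,4$. Majorizing by Fej\'er kernels, we find that the number of such $a$ is
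\[
 \ll\frac1{H_3H_4}\sum_{|j_3|\le H_3,\ |j_4|\le H_4}|S(j)|,\qquad
 S(j)=\sum_{a\in qJ\cap\Z}e^{2\pi iqF(a/q)},\quad F=j_3\phi_3+j_4\phi_4.
\]
We have $S(0)\ll qL^{-2}+1$. For $j\ne0$ we use the second derivative test \cite[Theorem 5.9]{Ti}. It shows that a subinterval of $J$ on which $|F''|\asymp\lambda$ contributes $O(\sqrt{q\lambda}+\sqrt{q/\lambda})$ to $S(j)$. Here $F''=\phi_3''(j_3+j_4\psi)$.

If $|j_3|$ exceeds a large multiple of $|j_4|$, then $|F''|\asymp|j|/L$ and $S(j)\ll L\sqrt{q|j|}$. There are $O(H_4^2)$ other $j\neq0$. For these, the set where $|j_3+j_4\psi|\le q^{-1/3}$ is an interval of length $O(q^{-1/3})$, and it contributes $O(q^{2/3})$. The rest of $J$ splits into $O(L)$ intervals with $q^{-1/3}L^{-1}\ll\lambda\ll|j|$. Hence $S(j)\ll L^2(\sqrt{q|j|}+q^{2/3})$.

Each $a$ accounts for probability $O(L^2/(qH_2))$. Summing over $q$, we obtain
\[
 \ll\frac R{H_2H_3H_4}+L^{O(1)}\Bigl(\frac{\sqrt{R(H_3+H_4)}}{H_2}+\frac{R^{2/3}H_4^2}{H_2H_3H_4}\Bigr).
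\]
This suffices, because $H_3+H_4\ll R^{1/3}H_4^{-2/3}$ and $R^{2/3}H_4^2\le R^{20/21}$.
\end{proof}

\begin{Lemma}\label{Lem:primal}
For $W_2,W_3\ge1$ and $0<\rho\le1$ we have
\[
 \EE\,\#\{(v_2,v_3)\in\Z^2\setminus\{0\}:|v_k|\le W_k,\ \|v_2\theta_2+v_3\theta_3\|\le\rho\}
 \ll L^3\bigl(\rho W_2W_3+\rho^{1/2}W_3^{3/2}\bigr).
\]
\end{Lemma}
\begin{proof}
Let $F(z)=v_2z+v_3\phi_3(z)$. The derivative $F'$ is monotone. On a subinterval of $J$ where $|F'|\ge\lambda$, the set where $\|F\|\le\rho$ has measure $O(\rho+\rho/\lambda)$, as we see by taking $F$ as the variable.

If $|v_2|$ exceeds a large multiple of $|v_3|$, then $|F'|\gg1$ and the measure is $O(\rho)$. Otherwise $v_3\ne0$ and $|F''|\asymp|v_3|/L$. Taking $\lambda=\sqrt{\rho|v_3|}$, we obtain the measure $O(\rho+L\sqrt{\rho/|v_3|})$. The second case occurs for $O(|v_3|)$ values of $v_2$, and summation gives the result.
\end{proof}

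\section{Equidistribution of the lattices}\label{Sec:equi}
For $\theta=(\theta_2,\theta_3,\theta_4)$ let $\mathbf u(\theta)$ be the identity matrix with its first row replaced by $(1,\theta)$. We put $\mathbf a=\mathrm{diag}(M,M_2^{-1},M_3^{-1},M_4^{-1})$ and $\Gamma_x=\mathbf a\mathbf u(\theta)\Z^4\in\cL$. Thus $\Gamma_x$ consists of the points
\begin{equation}\label{eq:lattice}
 (t,w)=\Bigl(\frac L\Delta(v_1+\theta_2v_2+\theta_3v_3+\theta_4v_4),\ \frac{v_2}{M_2},\frac{v_3}{M_3},\frac{v_4}{M_4}\Bigr),\qquad v\in\Z^4.
\end{equation}

\begin{Proposition}\label{Prop:equi}
Fix $1\le c<c'\le2$. If $x$ is uniformly distributed in $[cZ,c'Z]$, then the law of $\Gamma_x$ converges weakly to $\mu$ as $Z\to\infty$.
\end{Proposition}

We quote the nondivergence theorem of Kleinbock and Margulis \cite[Proposition 3.2 and Theorem 5.2]{KM}.

\begin{Lemma}\label{Lem:KM}
Let $g:\R\to\SL_d(\R)$ be a polynomial map and let $I$ be a bounded interval. Suppose that $\sup_I|g(z)w|\ge1$ for all nonzero $w\in\bigwedge^i\Z^d$ and $0<i<d$. Then the proportion of $z\in I$ for which $g(z)\Z^d$ has a nonzero vector shorter than $r$ is at most $Cr^\alpha$. The constants $C,\alpha>0$ depend only on $d$ and a bound for the degree of $g$.
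\end{Lemma}

Let $U=\{\mathbf u(r,0,0):r\in\R\}$. We use Ratner's theorem in the following form.

\begin{Lemma}\label{Lem:Ratner}
If the orbit $U\Gamma$ is not equidistributed with respect to $\mu$, then $U$ fixes a nonzero element of $\bigwedge^j\Gamma$ for some $j\in\{1,2,3\}$.
\end{Lemma}
\begin{proof}
Write $\Gamma=g\Z^4$, and let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\SL_4$ containing $g^{-1}Ug$. By \cite{Rt} and \cite[Proposition 3.2]{Sh1}, the orbit is equidistributed in $g\mathbf H(\R)^\circ\Z^4$. So $\mathbf H\ne\SL_4$. The group $\mathbf H$ is generated by the $\mathrm{Aut}(\C)$-conjugates of a connected unipotent group. Hence it is connected and has no nontrivial characters.

If $\mathbf H$ preserves a subspace of $\C^4$ of dimension $j\in\{1,2,3\}$, it fixes a nonzero vector of $\bigwedge^j\C^4$. Otherwise $\mathbf H$ is irreducible and semisimple. A proper subgroup of $\SL_4$ of this kind is conjugate to $\mathrm{SO}_4$, $\mathrm{Sp}_4$ or $\mathrm{Sym}^3\SL_2$. The first is excluded, because $\mathfrak{so}_4$ contains no matrix of rank one. The other two fix a nonzero vector of $\bigwedge^2\C^4$. In every case the space of fixed vectors is defined over $\Q$, so it contains a nonzero integral vector.
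\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:equi}]
Fix a small $\eta>0$. It suffices to prove the convergence for an arbitrary sequence of subintervals of $[Z,2Z]$ of length $Z^{1-\eta}$. On such an interval $z$ is asymptotically uniform on an interval $I$ of length $Z^{-\eta+o(1)}$. We replace $\mathbf a$ by its value at one point, and $\phi_3,\phi_4$ by Taylor polynomials of degree $\lceil2/\eta\rceil$, with error $O(Z^{-1})$. This multiplies the lattice by a matrix tending to the identity. We write $g(z)$ for the resulting polynomial map $\mathbf a\mathbf u(\theta(z))$.

\emph{Step 1: expansion.} Let $W$ be one of the representations
\[
 \textstyle\bigwedge^j\R^4\ (j=1,2,3),\qquad\mathrm{Sym}^2\R^4,\qquad(\mathrm{Sym}^2\R^4)^*,\qquad\mathfrak{sl}_4.
\]
We claim that $\sup_I|g(z)w|\to\infty$ uniformly for unit vectors $w\in W$.

We select some coordinates of $W$. For the first two types we take those involving the first basis vector. For quadratic forms we take those not involving the first variable. For $\mathfrak{sl}_4$ we take the off-diagonal entries of the first row. The entries of $\mathbf a$ are $\xi^{26},\xi^{-17},\xi^{-7},\xi^{-2}$ up to $Z^{o(1)}$, so $\mathbf a$ multiplies each selected coordinate by at least $\xi$.

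Put $\theta^0(z)=(z,\phi_3^0(z),\phi_4^0(z))$ and $l(z)=(1,\theta^0(z))$. The selected coordinates of $\mathbf u(\theta^0(z))w$ all vanish precisely in the following situations:
\begin{itemize}
\item for the first two types, the contraction of $w$ with $l(z)$ is zero;
\item for quadratic forms, $w$ vanishes on the kernel of $l(z)$;
\item for $\mathfrak{sl}_4$, $l(z)$ is a left eigenvector of $w$.
\end{itemize}
By Lemma \ref{Lem:curve}, the vectors $l(z)$ span $\R^4$ as $z$ runs over any infinite set near $\frac12$. Hence, for $w\ne0$, each situation occurs for only finitely many such $z$.

Since $W$ is finite dimensional, there is therefore an integer $n_0$ with the following property. For each unit vector $w$, some derivative of order at most $n_0$ of some selected coordinate has size $\gg1$ on a fixed neighbourhood of $\frac12$. That coordinate has size $\gg|I|^{n_0}$ somewhere on $I$. If $\eta n_0<\min\{\kappa/5,1/120\}$, the claim follows from Lemma \ref{Lem:curve}.

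\emph{Step 2: nondivergence.} Let $V=\bigwedge^j\R^4$ with $j\in\{1,2,3\}$. For $0<i<\dim V$, the representation $\bigwedge^iV$ is a direct sum of representations from Step 1. Indeed, for $j=2$ we have $\bigwedge^2V\cong\bigwedge^4V\cong\mathfrak{sl}_4$, $\bigwedge^5V\cong V$ and $\bigwedge^3V\cong\mathrm{Sym}^2\R^4\oplus(\mathrm{Sym}^2\R^4)^*$. Thus, for every fixed $b\in\SL(V)$ and large $Z$, Lemma \ref{Lem:KM} applies to $b\bigwedge^jg(z)$, with constants independent of $b$.

The case $j=1$, $b=1$ and Mahler's criterion show that our laws are tight. Let $\mu_\infty$ be a limit point. For all $b$ and $r$ we have
\[
 \mu_\infty\{\Gamma:b\textstyle\bigwedge^j\Gamma\text{ has a nonzero vector shorter than }r\}\le Cr^\alpha,
\]
because this set is open. The $U$-fixed vectors form a proper subspace of $V$, so we can choose a sequence of $b$ which contracts this subspace to $0$. We apply Fatou's lemma and let $r\to0$. It follows that, for $\mu_\infty$-almost all $\Gamma$, the group $U$ fixes no nonzero element of $\bigwedge^j\Gamma$. By Lemma \ref{Lem:Ratner}, $\mu_\infty$-almost every $U$-orbit is equidistributed.

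\emph{Step 3: invariance.} Since $M_3,M_4=o(M_2)$, for fixed $r$ we have
\[
 g\bigl(z+r/(MM_2)\bigr)=\mathbf u(r,o(1),o(1))\,g(z).
\]
The shift is $o(|I|)$, so $\mu_\infty$ is $U$-invariant. We average a test function along $U$ and use Step 2 with dominated convergence. This gives $\mu_\infty=\mu$.
\end{proof}

\section{$\kappa$-HCNs with large benefit, I}\label{Sec:large1}
In this section we assume $\Delta\ll\beta\ll L$ and write $V_k=V_k(2\beta)$. We first show that a $\kappa$-HCN with large benefit forces a good rational approximation to $\theta$.

\begin{Lemma}\label{Lem:flat}
Suppose that some $n\in\cR(x)$ satisfies $\beta<B(n)\le2\beta$. Then there is an integer $q$ with $1\le q\ll L/\beta$ and $\|q\theta_k\|\ll1/V_k$ for $k=2,3,4$.
\end{Lemma}
\begin{proof}
Let $K$ be the set of $k\in\{2,3,4\}$ with $V_k\ge C_0$, where $C_0$ is a large constant. For $k\notin K$ the required inequality is trivial. For $k\in K$, convexity gives a real interval $I_k$ of length $(V_k-1)/20$ such that $b_k\le\beta/10$ at its integer points. Put $c=-\sum_{k\ge2}(L\theta_km_k+\ell_k(m_k))$, so that $|c|\le D(n)$. We consider the parallelepiped of real vectors $(v_1,(m_k')_{k\in K})$ with
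\[
 m_k'\in I_k,\qquad-0.6\beta\le c+L\Bigl(v_1+\sum_{k\in K}\theta_km_k'\Bigr)\le-0.4\beta.
\]
Suppose that it contains an integer point, and put $m_k'=0$ for the other $k\ge2$. By Lemma \ref{Lem:basic} we have $|v_1|\ll L^2\sqrt{x_2\beta}$, and the point defines a monotone number $n'$. By \eqref{eq:comp} and \eqref{eq:negl},
\[
 -0.6\beta-o(\beta)\le\log\frac{n'}n\le-0.1\beta+o(\beta),\qquad
 \frac{f(n')-f(n)}\varepsilon\ge0.1\beta-o(\beta).
\]
This is impossible, since $n$ is a $\kappa$-HCN.

Khinchin's flatness theorem \cite[Chapter VII]{Ba} states that a convex body in $\R^d$ without integer points has width $O_d(1)$ with respect to some nonzero integral linear form. We write this form as $qv_1+\sum_{k\in K}j_km_k'$. Then $|q|\beta/L\ll1$ and $|j_k-q\theta_k|V_k\ll1$, with absolute constants. If $C_0$ is large, $q=0$ would force all $j_k=0$. Hence $q\ne0$.
\end{proof}

When $\beta$ is large, many levels can move, and counting all their positions is too wasteful. The next lemma avoids this. We put
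\[
 \delta=\xi^{-26.002},\qquad W_2=\xi^{16.999},\qquad W_3=\xi^{6.999},\qquad W_4=\xi^{1.999},
\]
so that $W_k\asymp\sqrt{\delta x_k}$.

\begin{Lemma}\label{Lem:pair}
There is a function $G(x)\ge0$ with $\EE\,G\le\xi^{25.997+o(1)}$ and the following property. Let $S\ge\xi^{-43}$. The number of $n\in\cR(x)$ with $B(n)\le2\beta$, whose displaced primes at level $2$ all satisfy $|\log(p/x_2)|\le S$, is at most
\[
 hZ^{o(1)}\Bigl(\delta^{-1}\min\{V_4,W_4\}\min\bigl\{V_3,W_3,\sqrt{SW_2/\delta}\bigr\}+G(x)\Bigr).
\]
\end{Lemma}
\begin{proof}
\emph{Step 1: midpoints.} By Lemma \ref{Lem:apriori}, the values of $\Phi(n)=\log n+f(n)/\varepsilon$ on $\cR(x)$ lie in $O(h/\delta)$ intervals of length $\delta$. We sort the numbers in question by this interval, by the sequence $(\nu_k\bmod2)$, and by the signs of $m_2$ and $m_3$. This gives at most $hZ^{o(1)}/\delta$ classes.

Let $n<n'$ lie in one class. Both $\log(n'/n)$ and $(f(n')-f(n))/\varepsilon$ lie in $(0,\delta]$. Let $n''$ be the monotone number whose $\nu_k$ are the averages of those of $n$ and $n'$. By convexity $n''<n'$, so $f(n'')<f(n')$. By concavity $f(n'')>f(n)$, so $n''>n$. Hence \eqref{eq:id} gives
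\[
 \sum_{k\ge1}\partial_k=\Bigl(\frac{\log n+\log n'}2-\log n''\Bigr)+\frac1\varepsilon\Bigl(f(n'')-\frac{f(n)+f(n')}2\Bigr)
 <\frac{\Phi(n')-\Phi(n)}2\le\frac\delta2.
\]
By Lemma \ref{Lem:basic} (4), we have $|v_k|\ll W_k$ for $k=2,3,4$ and $v_k=0$ for $k\ge5$. We now subdivide each class according to $\nu_4$, at the cost of a factor $O(\min\{V_4,W_4\})$.

For two members of one of the new classes we write $\beta_k=b_k(m_k')-b_k(m_k)$. We have $|v_1|\ll LW_2$. So \eqref{eq:comp}, \eqref{eq:negl} and \eqref{eq:ellb} give
\begin{equation}\label{eq:two}
 \beta_2+\beta_3=O(\delta),\qquad\|v_2\theta_2+v_3\theta_3\|\ll\delta+|\beta_3|.
\end{equation}
If $v_2=v_3=0$, then $|\log(n'/n)|\le\delta$ forces $v_1=0$, and the two members coincide.

\emph{Step 2: subdivision.} Fix a class. For $k=2,3$ let $I_k$ be the smallest interval containing its values of $m_k$, so that $|I_k|\ll W_k$. The function $b_k$ is monotone on $I_k$; let $\rho_k$ be its variation there. By \eqref{eq:two} and \eqref{eq:e},
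\[
 \rho_3=\rho_2+O(\delta),\qquad\rho_2\ll LSW_2.
\]
We apply the bound $\partial_k\le\delta/2$ to members attaining the two ends of $I_k$. By convexity, $b_k$ differs from its chord by $O(\delta)$ throughout $I_k$.

Put $\lambda_0=(1+\rho_3/\delta)^{1/2}$, and let $\lambda$ be the largest power of $2$ not exceeding $\min\{\lambda_0,W_3\}$. We cut $I_3$ into $\lceil\lambda_0\rceil$ equal pieces. This splits the class into $O(\min\{\lambda,V_3\})$ nonempty parts.

For two members of a part we have $|v_3|\ll W_3/\lambda_0$ and $|\beta_3|\ll\delta\lambda_0$, and therefore $|\beta_2|\ll\delta\lambda_0$. It follows that $|v_2|\ll W_2/\lambda_0$. Indeed, this is trivial for bounded $\lambda_0$, and for large $\lambda_0$ the chord of $b_2$ has slope of size $\gg\delta\lambda_0^2/W_2$. If $v_3\ne0$ then $\lambda\asymp\lambda_0$, and if $v_3=0$ then $\beta_3=0$. In both cases \eqref{eq:two} yields
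\begin{equation}\label{eq:box}
 |v_2|\le CW_2/\lambda,\qquad|v_3|\le CW_3/\lambda,\qquad\|v_2\theta_2+v_3\theta_3\|\le C\delta\lambda
\end{equation}
for a constant $C$. Let $K_\lambda(x)$ be the number of nonzero solutions of \eqref{eq:box}. Each part has at most $1+K_\lambda(x)$ members. So the class has
\[
 \ll\min\bigl\{V_3,W_3,\sqrt{LSW_2/\delta}\bigr\}+\lambda K_\lambda(x)
\]
members. This proves the bound with $G(x)=\delta^{-1}W_4\sum_\lambda\lambda K_\lambda(x)$, where $\lambda$ runs over the powers of $2$ in $[1,W_3]$. Finally, Lemma \ref{Lem:primal} gives
\[
 \EE\,G\ll L^4\bigl(W_2W_3W_4+\delta^{-1/2}W_3^{3/2}W_4\bigr)\le\xi^{25.997+o(1)}.\qedhere
\]
\end{proof}

\section{$\kappa$-HCNs with large benefit, II}\label{Sec:large2}
We now combine the two lemmas. We need no information on the primes near $x_3$ and $x_4$ beyond Lemma \ref{Lem:basic}. If these primes are sparse, then Lemma \ref{Lem:flat} is weaker, but there are also fewer numbers to count.

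\begin{Proposition}\label{Prop:tail}
For $T_0\ge2$ we have
\[
 \limsup_{Z\to\infty}\ \EE\Bigl(\frac L{hM}\#\{n\in\cR(x):B(n)>T_0\Delta\}\Bigr)\ll T_0^{-1/2}.
\]
\end{Proposition}
\begin{proof}
Let $\Delta_0$ be the minimum of $\Delta$ on $[Z,2Z]$. We let $\beta=T\Delta_0$ with $T=T_0,2T_0,4T_0,\dots$, and put
\[
 R_\beta(x)=\#\{n\in\cR(x):\beta<B(n)\le2\beta\},\qquad V_k=V_k(2\beta).
\]
By Lemma \ref{Lem:apriori} only $O(L)$ values of $\beta$ occur, and all of them are $O(L)$.

\emph{Case 1: $T\le\xi^{1/2}$.} We have $V_k\ll M_k\sqrt T$ for $k=2,3,4$. By Lemma \ref{Lem:triv}, the set $\cB$ contributes at most $h\xi^{25.75+o(1)}$ to $\EE R_\beta$. Outside $\cB$ we have $R_\beta\ll(h/L)V_2V_3V_4$. So the points $x$ with $V_2V_3V_4\le M/T$ contribute $O(hM/(LT))$.

For the remaining $x$ we have $M_kT^{-2}\ll V_k\ll M_k\sqrt T$. This leaves $O(\log^3T)$ dyadic ranges for $(V_2,V_3,V_4)$. In each of them, Lemmas \ref{Lem:flat} and \ref{Lem:dual} with $R\asymp M/T$ and $H_k\asymp V_k$ bound the probability that $R_\beta\ne0$. The contribution of one range is therefore
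\[
 \ll\frac hL\Bigl(\frac MT+L^{O(1)}(M/T)^{2/3}V_3V_4^{2/3}\Bigr)\ll\frac{hM}{LT}+h\xi^{77/3+o(1)}T^{1/6}.
\]
The last term is at most $h\xi^{25.75+o(1)}$. Summing over $T$, we find that Case 1 contributes $O(T_0^{-1/2})+o(1)$ to the expectation in the proposition.

\emph{Case 2: $T>\xi^{1/2}$.} It suffices to show that $\EE R_\beta\ll h\xi^{25.998}$. The term $G(x)$ in Lemma \ref{Lem:pair} is then harmless, and we omit it below.

Let $\eta$ be the reciprocal of a large fixed even integer, and let $\tau$ run over $\eta\Z\cap[\frac12,28]$. Put $H=C\xi^{17+\tau/2}$. Let $\cE_\tau$ be the set of $x$ for which one of the intervals $(x_2+jH,x_2+(j+1)H]$, $-2\le j\le1$, contains fewer than $cH/L$ primes. For suitable constants $C$ and $c$, Lemma \ref{Lem:exc} with $\theta=(17+\tau/2)/60$ gives
\begin{equation}\label{eq:Etau}
 \PP(\cE_\tau)\le\xi^{-2-0.3\tau+o(1)}.
\end{equation}
Suppose that $x\notin\cE_\tau$ and $\beta\le\xi^{\tau-26-\eta}$. If a prime at distance more than $2H$ from $x_2$ were displaced at level $2$, then \eqref{eq:e} would give $b_2\gg H^2/x_2\gg\xi^{\tau-26}$. Thus Lemma \ref{Lem:pair} covers all numbers counted by $R_\beta$, with $S\asymp\xi^{\tau/2-43}$. Consequently
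\begin{equation}\label{eq:pairuse}
 R_\beta\le h\xi^{26.003+o(1)}\min\{V_4,\xi^2\}\min\{V_3,\xi^{\tau/4}\}.
\end{equation}
For $\tau=28$ this holds for every $x$, as we see by taking $S=1$ and using $W_3\le\xi^7$.

From now on $\tau$ is the least point of our set with $\beta\le\xi^{\tau-26-\eta}$. Then $\beta=\xi^{\tau-26+O(\eta)}$. Suppose first that $x\in\cE_{\tau'}$ for some $\tau'\ge\tau$, and take the largest such $\tau'$. We apply \eqref{eq:pairuse} with $\min\{\tau'+\eta,28\}$ in place of $\tau$. By \eqref{eq:Etau}, these $x$ contribute to $\EE R_\beta$ at most
\[
 h\xi^{26.003+(2+\tau'/4)-(2+0.3\tau')+O(\eta)}\le h\xi^{25.978+O(\eta)}.
\]

For the other $x$ we have $x\notin\cE_\tau$. The primes in $(x_2,x_2+H]$ and Lemma \ref{Lem:basic} (2) then show that $V_2=\xi^{17+\tau/2+O(\eta)}$. We split these $x$ into $O(L^2)$ sets on which $V_3\asymp\xi^{\alpha_3}$ and $V_4\asymp\xi^{\alpha_4}$, where
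\[
 0\le\alpha_3\le7+\tau/2,\qquad0\le\alpha_4\le2+\tau/2.
\]
On such a set we have the two bounds $R_\beta\le h\xi^{26.003+c_i+O(\eta)}$, with
\begin{align*}
 c_1&=\tau/2-9+\alpha_3+\alpha_4+(\tau/2-1)_++(\tau/2-3)_+\qquad(\text{for }\tau\le7),\\
 c_2&=\min\{\alpha_4,2\}+\min\{\alpha_3,\tau/4\}.
\end{align*}
The second is \eqref{eq:pairuse}. For the first we count all choices of $\nu_1,\dots,\nu_6$, using Lemma \ref{Lem:basic} (2) for $V_5$ and $V_6$. Since $\beta=o(1/x_7)$ when $\tau\le7$, parts (3) and (4) of that lemma leave $Z^{o(1)}$ choices for $(\nu_k)_{k\ge7}$.

It remains to bound the probability that $x$ lies in the given set and $R_\beta\ne0$. We use Lemma \ref{Lem:flat}, which gives $q\le\xi^{26-\tau+O(\eta)}$.

If $\tau\ge9$, we use only the condition on $\|q\theta_2\|$. Summing over $q$, we bound the probability by $\xi^{9-3\tau/2+O(\eta)}$. This is sufficient, because
\[
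 c_2+9-3\tau/2\le11-5\tau/4\le-1/4.
\]
If $\tau\le9$, we put $\gamma=\min\{\alpha_4,(26-\tau)/7\}$ and apply Lemma \ref{Lem:dual} with $H_3=\xi^{\alpha_3}$ and $H_4=\xi^\gamma$. The probability is at most $(\xi^{-d_1}+\xi^{-d_2})\xi^{O(\eta)}$, where
\[
 d_1=3\tau/2-9+\alpha_3+\gamma,\qquad d_2=7\tau/6-1/3+\gamma/3.
\]
We note that $\gamma\ge\min\{\alpha_4,2\}$, and that $\gamma=\alpha_4$ for $\tau\le1.9$. Therefore
\begin{alignat*}{2}
 c_1-d_1&\le-\tau/2+(\tau/2-1)_++(\tau/2-3)_+\le-1/4&\qquad&(1/2\le\tau\le7),\\
 c_2-d_1&\le9-3\tau/2\le-3/2&&(7\le\tau\le9),\\
 c_1-d_2&\le\tau/6-1/3\le-1/60&&(1/2\le\tau\le1.9),\\
 c_2-d_2&\le5/3-11\tau/12\le-3/40&&(1.9\le\tau\le9).
\end{alignat*}
In all cases the contribution is at most $h\xi^{26.003-1/60+O(\eta)}$. Taking $\eta$ small, we obtain the required bound.
\end{proof}

\section{Proof of Theorem \ref{Thm1} and Corollary \ref{Cor2}}\label{Sec:pf1}
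Fix $u\ge0$, and let $\cR_u(x)$ be the set of $n\in\cR(x)$ satisfying \eqref{eq:gap}. We first explain how local counts give global ones. For a large constant $Y_0$ we put
\[
 I_u(Y)=\int_{Y_0}^Y\frac{\#\cR_u(x)}{x^{3/5}}\,dx.
\]
A $\kappa$-HCN $n$ satisfying \eqref{eq:gap} has weight at most $1+o(1)$ in this integral, as $n\to\infty$. The weight is $1+o(1)$ if $P(n)\le Y$, and it is $0$ if $P(n)>Y+Y^{3/5}$. Since $\log n\sim P(n)$ by Lemma \ref{Lem:apriori}, for fixed $\eta>0$ and large $X$ we have
\begin{equation}\label{eq:global}
 (1-\eta)I_u\bigl((1-\eta)\log X\bigr)-O_\eta(1)\le Q_\kappa(X;u)\le(1+\eta)I_u\bigl((1+\eta)\log X\bigr)+O_\eta(1).
\end{equation}
We also note that
\begin{equation}\label{eq:int}
 \int_{Y_0}^Y\frac ML\,dx\sim\frac{60}{73}A_\kappa\frac{Y^{73/60}}{(\log Y)^{8/5}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm1}]
By \eqref{eq:global} and \eqref{eq:int} it suffices to show that, for fixed $1\le c<c'\le2$,
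\begin{equation}\label{eq:local}
 \frac1{(c'-c)Z}\int_{cZ}^{c'Z}\frac L{hM}\#\cR_u(x)\,dx\longrightarrow\Psi(u).
\end{equation}
We fix $T\ge2$ and first count the numbers with $B(n)\le T\Delta$. By Lemmas \ref{Lem:basic} (2) and \ref{Lem:triv}, in this count we may discard $\cB$ and any set of $x$ of probability $o(1)$.

For $k=2,3,4$, the quantity $M_k$ is $x_k$ raised to the power $17/60$, $7/40$ and $1/15$ respectively, up to $Z^{o(1)}$. Our assumption says that $1-2/A<1/15$. So we may assume that (P3) holds at $x_2,x_3,x_4$ with some $\theta<1/15$. Then, for $j\ll M_k$, the $j$-th prime on either side of $x_k$ is at distance $jL/k+o(M_kL)$ from $x_k$. By \eqref{eq:e},
\begin{equation}\label{eq:quad}
 b_k(m)=\frac{\kappa L^2m^2}{2kx_k}+o(\Delta)=\Delta\Bigl(\frac{m^2}{M_k^2}+o(1)\Bigr)\qquad(|m|\ll M_k).
\end{equation}
A monotone $n$ with $B(n)\ll\Delta$ has $m_k=0$ for $k\ge5$. Its vector
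\[
 y=(m_2/M_2,\ m_3/M_3,\ m_4/M_4)
\]
is bounded, and $B(n)=\Delta(|y|^2+o(1))$. Every bounded $y$ of this form occurs for $(1+o(1))h/L$ such numbers in $\cM(x)$.

Let $n\in\cM(x)$ be such a number. Let $v\in\Z^4$ correspond to a bounded point $(t,w)$ in \eqref{eq:lattice}, and define $n'$ by $m_k'=m_k+v_k$ for $k\le4$. By \eqref{eq:comp}, \eqref{eq:quad} and $\ell_k\ll b_k/L$, we have
\begin{equation}\label{eq:dict}
 \frac{\log(n'/n)}\Delta=t+o(1),\qquad\frac{f(n')-f(n)}{\varepsilon\Delta}=t+|y|^2-|y+w|^2+o(1).
\end{equation}
The right side of \eqref{eq:gap} is $(u+o(1))\Delta$. For real $\eta$, let $\mathcal S_\eta$ be the set of $(\Gamma,y)\in\cL\times\R^3$ such that $\Gamma$ has no nonzero point with
\[
 |y+w|^2-|y|^2-\eta\le t\le u+\eta.
\]
We claim that, for fixed $\eta>0$ and large $Z$,
\begin{equation}\label{eq:sandwich}
 (\Gamma_x,y)\in\mathcal S_\eta\ \Longrightarrow\ n\in\cR_u(x)\ \Longrightarrow\ (\Gamma_x,y)\in\mathcal S_{-\eta}.
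\end{equation}

Suppose that $n\notin\cR_u(x)$. Then there is a $\kappa$-HCN $n'\ne n$ with $f(n')\ge f(n)$ and $\log(n'/n)\le(u+o(1))\Delta$. By Lemma \ref{Lem:rival}, we have $B(n')\ll\Delta$ and $|\log(n'/n)|\ll\Delta$. Hence $n'$ corresponds to a bounded nonzero point of $\Gamma_x$, and \eqref{eq:dict} shows that $(\Gamma_x,y)\notin\mathcal S_\eta$.

Suppose next that $(\Gamma_x,y)\notin\mathcal S_{-\eta}$. Then \eqref{eq:dict} gives $n'$ with $f(n')>f(n)$ and $\log(n'/n)<(u-\eta/2)\Delta$. If $n'<n$, then $n$ is not a $\kappa$-HCN. If $n'>n$ and $n$ is a $\kappa$-HCN, then $n^+\le n'$ and \eqref{eq:gap} fails. This proves \eqref{eq:sandwich}.

The vectors $y$ form a grid whose mesh tends to $0$ and whose cells have volume $1/M$. We give each of them the weight $1/M$. By Proposition \ref{Prop:equi}, the distribution of $(\Gamma_x,y)$ then converges to $d\mu\,dy$ on $\cL\times\{|y|^2\le T\}$. By Siegel's mean value theorem, the boundary of $\mathcal S_\eta$ is null, and the measure of $\mathcal S_\eta\cap\{|y|^2\le T\}$ is continuous in $\eta$. We let $Z\to\infty$ and then $\eta\to0$ in \eqref{eq:sandwich}. The contribution of the numbers with $B(n)\le T\Delta$ to \eqref{eq:local} thus tends to
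\[
 \int_{|y|^2\le T}\mu\{\Gamma:\Gamma\cap\cP(y,u)=\{0\}\}\,dy.
\]
By Proposition \ref{Prop:tail}, the other numbers contribute $O(T^{-1/2}/(c'-c))+o(1)$. Letting $T\to\infty$, we obtain \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
The formula is the case $\kappa=1$, $u=0$ of Theorem \ref{Thm1}. For the second claim we use \eqref{eq:sandwich} with $u=0$. The condition $(\Gamma_x,y)\in\mathcal S_\eta$ does not involve $\nu_1$. When it holds, all the $(1+o(1))h/L$ numbers in $\cM(x)$ attached to $y$ are superabundant, and all but two of them have the stated property. By the proof above, the remaining superabundant numbers make an arbitrarily small contribution to \eqref{eq:local} when $T$ is large and $\eta$ is small. The argument for \eqref{eq:global} now gives the claim.
\end{proof}

\section{Proof of Theorem \ref{Thm3}}\label{Sec:pf3}
In this section we make no assumption on the zeros of $\zeta(s)$. By \eqref{eq:global} and \eqref{eq:int} it suffices to prove that
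\[
 \EE\Bigl(\frac L{hM}\#\cR(x)\Bigr)\asymp1.
\]

\begin{proof}[Proof of the upper bound]
The numbers with $B(n)\le2\Delta$ contribute $O(1)$ by Lemmas \ref{Lem:basic} (2) and \ref{Lem:triv}. The others contribute $O(1)$ by Proposition \ref{Prop:tail}.
\end{proof}

\begin{proof}[Proof of the lower bound]
Let $C$ be a large constant, and then fix a small $\omega>0$. We consider the points $x\notin\cB$ with the following two properties:
\begin{itemize}
\item[(a)] the lattice $\Gamma_x$ has no nonzero vector shorter than $C\omega$;
\item[(b)] for $k=2,3,4$, the interval $(x_k,x_k+\omega M_kL]$ contains at least $\omega M_k$ primes.
\end{itemize}
By Proposition \ref{Prop:equi}, (a) holds with probability at least $0.99$ if $\omega$ is small and $Z$ is large. For $k=2,3$, (b) holds with probability $1-o(1)$ by (P2) and (P3), since $17/60$ and $7/40$ exceed $1/6$. For $k=4$, we divide the number of primes in the interval by $\omega M_4$. This quotient has mean $4+o(1)$ by the prime number theorem, and it is at most $120+o(1)$ by (P1). So it is at least $1$ with probability at least $0.024$. Altogether, our set of $x$ has probability at least $0.01$.

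For such an $x$, take any $n\in\cM(x)$ with $0\le m_k\le\omega M_k$ for $k=2,3,4$ and $m_k=0$ for $k\ge5$. There are $\gg\omega^3hM/L$ such numbers, and they satisfy $B(n)\ll\omega^2\Delta$ by (b) and \eqref{eq:e}.

Suppose that $n$ is not a $\kappa$-HCN. Then some $\kappa$-HCN $n'<n$ has $f(n')\ge f(n)$. Lemma \ref{Lem:rival} gives
\[
 B(n')+|\log(n'/n)|\ll\omega^2\Delta.
\]
Hence $m_k'=0$ for $k\ge5$, and $|v_k|\ll\omega M_k$ for $k=2,3,4$ by Lemma \ref{Lem:basic} (2). By \eqref{eq:comp}, the point \eqref{eq:lattice} is a nonzero vector of $\Gamma_x$ of length $O(\omega)$. The implied constant is independent of $C$ and $\omega$, so this contradicts (a). Thus all our numbers $n$ belong to $\cR(x)$, and the lower bound follows.
\end{proof}

\end{document}
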